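\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{para}[thm]{}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\sE}{\mathscr E}
\newcommand{\sL}{\mathscr L}
\newcommand{\Er}{\textup{(E$_r$)}}

\title{\textbf{\large RATIONALLY CONNECTED VARIETIES OVER HENSELIAN $C_1$ FIELDS}}
\author{Claude}
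\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The $C_1$ conjecture of Lang, Manin and Koll\'ar asserts that a smooth projective separably
rationally connected variety over a $C_1$ field has a rational point. We prove it for all
henselian valued fields, with arbitrary value group, whose residue field has characteristic zero
and is algebraically closed or pseudo algebraically closed. We also determine exactly which of
these fields are $C_1$. As a consequence, for any bounded family of varieties, the conjecture
holds over all $C_1$ algebraic extensions of local fields of large residue characteristic. The
main tool is a fixed point formula for a cyclic group, read modulo a prime that does not divide
the order of the group.
\end{abstract}

\tableofcontents

\section{The $C_1$ conjecture for henselian fields of arbitrary rank.}\label{sec:intro}

A field is $C_1$ if every form of degree $d\geqslant 1$ in more than $d$ variables over it has a
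nontrivial zero. This property passes to algebraic extensions \cite{Lang}. The smooth
hypersurfaces in this range of degrees are the Fano ones, and the following conjecture says that
only their rational connectedness should matter (see the surveys \cite{CT,Esn23,Wit}).

\begin{conj}[Lang--Manin--Koll\'ar]\label{conj}
Every smooth projective separably rationally connected variety over a $C_1$ field has a rational
point.
\end{conj}

It is known over finite fields \cite{Esn03}, over function fields of curves over algebraically
closed fields \cite{GHS,dJS}, over their completions \cite{CT}, and over function fields of real
curves without real points \cite{Wu}. It is trivial over a pseudo algebraically closed (PAC)
field, that is, a field over which every geometrically integral variety has a rational point.
Algebraically closed fields and pseudo-finite fields are PAC.

We study the conjecture over henselian valued fields. Here, it is already unclear which fields
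satisfy the hypothesis. Indeed, Ax \cite{Ax} used valuations of higher rank to construct fields
of cohomological dimension one that are not $C_1$ (see also \cite{CP}). Our main result answers
both questions when the residue field is PAC of characteristic zero. For an ordered abelian group
$\Gamma$ and a prime $\ell$, let $\Delta_\ell\subseteq\Gamma$ be the largest $\ell$-divisible
convex subgroup.

\begin{thm}\label{thm:main}
Let $K$ be a henselian valued field with value group $\Gamma$, whose residue field $k$ is PAC of
characteristic zero. The following are equivalent.
\begin{enumerate}[\upshape(i)]
\item\label{it:C1} The field $K$ is $C_1$.
\item\label{it:RC} Every smooth projective rationally connected $K$-variety has a $K$-point.
\item\label{it:crit} For every prime $\ell$ with $\Gamma\neq\ell\Gamma$, the index
$(\Gamma:\ell\Gamma)$ equals $\ell$, and there is a prime $r\neq\ell$ such that the absolute
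Galois group of $k$ is pro-$r$ and $\Delta_\ell$ is divisible by every prime other than $r$.
\end{enumerate}
\end{thm}

In particular, Conjecture~\ref{conj} holds for all algebraic extensions of
$\C((t_1))\cdots((t_n))$ and for all Hahn series fields $\C((\Gamma))$. It also follows that a
smooth projective rationally connected variety over an arbitrary $C_1$ field has a point over the
strict henselisation at each valuation of residue characteristic zero.

\begin{rem}\label{rem:example}
Condition \eqref{it:crit} depends on the order of $\Gamma$. Give
$\Gamma=\Z[1/2]\oplus\Z_{(2)}$ one of its two lexicographic orders. In both cases, $\C((\Gamma))$
has absolute Galois group $\widehat\Z$. It is $C_1$ when the summand $\Z_{(2)}$ is convex, and it
is not $C_1$ when the summand $\Z[1/2]$ is convex.
\end{rem}

Allowing PAC residue fields gives an arithmetic application. It covers all $C_1$ algebraic
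extensions of $\Q_p$, of $\F_p((t))$ and of higher local fields.

\begin{cor}\label{cor:arith}
Let $S$ be a scheme of finite type over $\Z$, and let $X\to S$ be a smooth projective morphism
with separably rationally connected geometric fibres. There is an integer $p_0$ with the following
property. If $K$ is a henselian valued $C_1$ field whose residue field is algebraic over $\F_p$
for a prime $p>p_0$, then $X(K)\to S(K)$ is surjective.
\end{cor}

Two cases of the implication \eqref{it:crit}$\Rightarrow$\eqref{it:RC} were available before.
For divisible $\Gamma$, it follows from the theorem of Hogadi and Xu \cite{HX}, and is contained
in the transfer principle of Kartas \cite{Kar} (see also \cite{GK}). For $k$ algebraically closed
and $\Gamma$ elementarily equivalent to a subgroup of $\Q$, it follows from \cite{GHS} and the
Ax--Kochen--Ershov theorem. Neither case includes the $C_1$ field of Remark~\ref{rem:example}.
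As for Corollary~\ref{cor:arith}, Duesler and Knecht \cite{DK} treated the maximal unramified
extension of $\Q_p$, and Kartas \cite{Kar} treated maximal totally ramified extensions of local
fields, for every $p$. We do not prove Conjecture~\ref{conj} for all henselian fields: general
residue fields and small residue characteristics are not covered here.

The new geometric input is the following theorem. Given a prime $r$, we say that a field $\kappa$
of characteristic zero satisfies \Er{} if $r$ divides $\chi(Z,\cO_Z)$ for every smooth projective
$\kappa$-scheme $Z$ with $Z(\kappa)=\emptyset$. A projective scheme $V$ over a field $F$ is
\emph{$\cO$-acyclic} if $H^0(V,\cO_V)=F$ and $H^i(V,\cO_V)=0$ for $i>0$.

\begin{thm}\label{thm:key}
Let $r$ be a prime, and let $K$ be a henselian valued field such that
\begin{itemize}
\item[$\circ$] the residue field has characteristic zero and satisfies \Er, and
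\item[$\circ$] the value group is elementarily equivalent to a nonzero $r$-divisible subgroup
of $\Q$.
\end{itemize}
Then every smooth projective $\cO$-acyclic $K$-variety has a $K$-point.
\end{thm}

Property \Er{} comes from the work of Esnault, Levine and Wittenberg \cite{ELW}, who relate Euler
characteristics to degrees of zero-cycles. We need rational points, which are not implied by
zero-cycles of degree one. For instance, Lafon \cite{Laf} found an Enriques surface without a
point over $\C((t))$, and such a surface has a zero-cycle of degree one by \cite{ELW}. This
example also shows that the $r$-divisibility in Theorem~\ref{thm:key} cannot be dropped.

\begin{para}\textbf{Outline of the proof.}
\begin{enumerate}[(1)]
\item Forms of the type used by Ax show that a $C_1$ field satisfies \eqref{it:crit}
(Proposition~\ref{prop:necessary}).
\item Condition \eqref{it:crit} provides a coarsening of the valuation that falls either under
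one of the two known cases or under Theorem~\ref{thm:key} (Proposition~\ref{prop:structure}).
\item To prove Theorem~\ref{thm:key}, we degenerate the variety and make a ramified base change
of degree $r^ae$, with $e$ prime to $r$. The new special fibre is $\cO$-acyclic and carries an
action of $\mu_e$. Its Lefschetz number is $1$, so \Er{} forces a rational fixed point
(Proposition~\ref{prop:fixed}). This point lifts after extracting only $r$-power roots of the
uniformiser (Lemma~\ref{lem:lift}).
\end{enumerate}
\end{para}

\subsection*{Notations and conventions}
\begin{itemize}
\item[$\circ$] Rational connectedness is meant geometrically. Euler characteristics are computed
over the ground field.
\item[$\circ$] A field is \emph{$r$-special} if the degrees of its finite extensions are powers
of $r$. This includes algebraically closed fields.
\item[$\circ$] For a field $\kappa$ and a group $\Z\subseteq\Lambda\subseteq\Q$, we write
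$\kappa\{y^\Lambda\}$ for the $y$-adic henselisation of $\kappa(y^\lambda:\lambda\in\Lambda)$,
and $\kappa\{y\}$ when $\Lambda=\Z$. It has residue field $\kappa$ and value group $\Lambda$, and
it is the union of the fields $\kappa\{y^{1/n}\}$ with $1/n\in\Lambda$.
\end{itemize}

\section{Rational fixed points on degenerations.}\label{sec:fixed}

This section proves Theorem~\ref{thm:key}. We first establish a fixed point theorem over fields
with property \Er. We then apply it to the special fibre of a cyclic base change.

\begin{lem}\label{lem:devissage}
Let $\kappa$ satisfy \Er, and let $Z$ be a projective $\kappa$-scheme with $Z(\kappa)=\emptyset$.
Then $r$ divides $\chi(Z,\sE)$ for every coherent sheaf $\sE$ on $Z$.
\end{lem}

\begin{proof}
We use induction on the dimension of the support. By d\'evissage, we may take $\sE=\cO_Y$ for an
integral closed subscheme $Y\subseteq Z$. Let $\rho\colon Y'\to Y$ be a projective resolution.
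Since $Y'(\kappa)=\emptyset$, the prime $r$ divides $\chi(\cO_{Y'})$. The sheaves
$\rho_*\cO_{Y'}/\cO_Y$ and $R^i\rho_*\cO_{Y'}$ for $i>0$ have supports of smaller dimension.
Hence $\chi(\cO_Y)\equiv\chi(\cO_{Y'})\bmod r$.
\end{proof}

The next proof is a version, modulo $r$, of the localisation argument behind the coherent
Lefschetz formula \cite{Don,BFQ}. We identify representations of $\mu_e$ with vector spaces
graded by weights in $\Z/e$, so $\kappa$ need not contain any roots of unity.

\begin{prop}\label{prop:fixed}
Let $\kappa$ satisfy \Er, and let $e\geqslant1$ be prime to $r$. Let $Z$ be an $\cO$-acyclic
projective $\kappa$-scheme with an action of $\mu_e$ and a finite invariant morphism
$q\colon Z\to Y$ to a projective $\kappa$-scheme. Then $Z$ has a $\kappa$-point fixed by $\mu_e$.
\end{prop}

\begin{proof}
Choose $\zeta\in\overline{\F}_r^{\times}$ of order $e$. For a $\mu_e$-equivariant coherent sheaf
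$\sE$ on $Z$, put
\[
\tau(\sE)=\sum_{a\in\Z/e}\zeta^a\sum_i(-1)^i\dim_\kappa H^i(Z,\sE)_a
=\sum_{a\in\Z/e}\zeta^a\,\chi\bigl(Y,(q_*\sE)_a\bigr)\in\overline{\F}_r .
\]
The function $\tau$ is additive in short exact sequences, and $\tau(\cO_Z)=1$. Suppose that no
$\kappa$-point of $Z$ is fixed. We reach a contradiction by showing that $\tau(\sE)=0$ for all
$\sE$, by noetherian induction on the support $T$ of $\sE$. We give $T$ its reduced structure. It
is $\mu_e$-stable because $\mu_e$ is smooth.

Choose an ample line bundle on $Y$ whose pullback $\sL$ to $Z$ is very ample, and give $\sL$ its
natural linearisation. There are two cases.

Suppose first that all sections in $H^0(Z,\sL)$ of nonzero weight vanish on $T$. In the
equivariant embedding given by $\sL$, the scheme $T$ then lies in a linear subspace on which
$\mu_e$ acts trivially. Thus, the action on $T$ is trivial, and $T(\kappa)=\emptyset$. Filtering
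$\sE$ by the powers of the ideal of $T$, we may assume that $\sE$ is a sheaf on $T$. It is then
the direct sum of its weight subsheaves. Their Euler characteristics are divisible by $r$ by
Lemma~\ref{lem:devissage}, so $\tau(\sE)=0$.

Otherwise, some section $\sigma\in H^0(Z,\sL)$ of weight $a\neq0$ does not vanish identically on
$T$. Put $\varphi(j)=\tau(\sE\otimes\sL^j)$ for $j\in\Z$. The map
\[
\sigma\colon\sE\otimes\sL^j\longrightarrow\sE\otimes\sL^{j+1}
\]
raises weights by $a$, and its kernel and cokernel are supported on a proper closed subset of
$T$. The induction hypothesis gives $\varphi(j+1)=\zeta^a\varphi(j)$. In terms of the difference
operator $\nabla\varphi(j)=\varphi(j+1)-\varphi(j)$, this reads $\nabla\varphi=(\zeta^a-1)\varphi$.
On the other hand, $\sL$ comes from $Y$. By the projection formula, $\varphi$ is therefore a
linear combination of reductions modulo $r$ of Hilbert polynomials. Hence $\nabla^n\varphi=0$ for
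large $n$. Since $\zeta^a\neq1$, we conclude that $\varphi=0$. In particular, $\tau(\sE)=0$.
\end{proof}

\begin{para}\label{para:models}\textbf{Models.}
Let $\kappa$ be a field of characteristic zero, and let $V$ be a connected smooth projective
scheme over $\kappa\{y\}$. This field is the union of the function fields of the \'etale
neighbourhoods $(C,0)\to(\mathbb A^1_\kappa,0)$ with $0\in C(\kappa)$. By spreading out and
resolving singularities, we find
\begin{itemize}
\item[$\circ$] such a connected curve $C$, on which $y$ vanishes only at $0$, and
\item[$\circ$] a flat projective morphism $\cV\to C$ whose base change to $\kappa\{y\}$ is $V$,
such that $\cV$ is smooth over $\kappa$ and the fibre $\cV_0$ has strict normal crossings support.
\end{itemize}
Let $M\geqslant1$ be a common multiple of the multiplicities of $\cV_0$. Let $C'\to C$ be the
cover $s^M=y$, and let $\cW$ be the normalisation of $\cV\times_CC'$. The curve $C'$ is smooth,
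and $\cW$ is flat and projective over it. Let $W\subset\cW$ be the fibre $s=0$. The group $\mu_M$
acts on $\cW$ over $\cV$, with $s$ of weight $1$. It preserves $W$, and $W\to\cV_0$ is finite and
invariant.

Near a point $x\in\cV_0(\kappa)$, we can write
\begin{equation}\label{eq:local}
y=u\,x_1^{m_1}\cdots x_c^{m_c},\qquad g=\gcd(m_1,\dots,m_c),
\end{equation}
where $u$ is a unit, the $m_i$ are positive divisors of $M$, and $x_1,\dots,x_c$ are part of a
regular system of parameters.
\end{para}

\begin{lem}\label{lem:lift}
Keep the notation of \textup{\ref{para:models}}.
\begin{enumerate}[\upshape(a)]
\item\label{lift:a} Let $\Z\subseteq\Lambda\subseteq\Q$ be a dense subgroup, and let
$x\in\cV_0(\kappa)$. If $1/g\in\Lambda$ and $u(x)$ is a $g$-th power in $\kappa$, then $V$ has a
point over $\kappa\{y^\Lambda\}$.
\item\label{lift:b} Let $e$ divide $M$, and let $w\in W(\kappa)$ be fixed by $\mu_e$. At the
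image $x$ of $w$, the integer $g$ divides $M/e$, and $u(x)$ is a $g$-th power in $\kappa$.
\end{enumerate}
\end{lem}

\begin{proof}
\eqref{lift:a}: By Hensel's lemma, $u=z^g$ for a unit $z$ of the henselisation $\cO^h_{\cV,x}$.
Choose integers $b_i$ with $\sum b_im_i=g$. Replacing $x_i$ by $z^{b_i}x_i$, we arrange that
$y=\prod x_i^{m_i}$. We complete the $x_i$ to a regular system of parameters $x_1,\dots,x_N$.
Then $\cO^h_{\cV,x}$ is the henselisation of $\kappa[x_1,\dots,x_N]$ at the origin.

The equation $\sum m_i\gamma_i=1$ has the solution $(b_i/g)\in\Lambda^c$. We may add to it any
$\Lambda$-linear combination of integral solutions of the homogeneous equation. Since $\Lambda$ is
dense, the solutions in $\Lambda^c$ are dense among the real ones. Hence there is one with all
$\gamma_i>0$. Sending $x_i$ to $y^{\gamma_i}$ for $i\leqslant c$, and to $0$ for $i>c$, defines a
local $\kappa$-homomorphism from $\cO^h_{\cV,x}$ to the valuation ring of $\kappa\{y^\Lambda\}$.
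It sends $y$ to $y$, so it restricts to the natural inclusion on $\cO^h_{C,0}$. It therefore gives
a point of $V$.

\eqref{lift:b}: The rational function $z=s^{M/g}/\prod x_i^{m_i/g}$ on $\cW$ satisfies $z^g=u$.
As $\cW$ is normal, $z$ is a unit over a neighbourhood of $x$. Thus $u(x)=z(w)^g$. Moreover, $z$
has weight $M/g$, and a function of nonzero weight modulo $e$ vanishes at every $\mu_e$-fixed
point. So $e$ divides $M/g$, that is, $g$ divides $M/e$.
\end{proof}

The following is a standard consequence of Koll\'ar's theorem \cite[Theorem~2.1]{Kol86}: for a
surjection of projective varieties in characteristic zero with smooth source, the higher direct
images of the canonical sheaf are torsion-free.

\begin{lem}\label{lem:acyclic}
In \textup{\ref{para:models}}, if $V$ is $\cO$-acyclic, then so is $W$.
\end{lem}

\begin{proof}
The variety $\cW$ is a normal cyclic cover of a smooth variety, branched along a normal crossings
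divisor. Over $\overline\kappa$, it therefore has quotient singularities \cite[\S3]{EV}, which are
rational. Let $f\colon\cW\to C'$ be the projection, and let $f'\colon\cW'\to C'$ be its composite
with a projective resolution. Then $Rf_*\cO_{\cW}=Rf'_*\cO_{\cW'}$. We apply Koll\'ar's theorem to
a compactification of $f'$. As $C'$ is a smooth curve, all the sheaves $R^jf'_*\omega_{\cW'}$ are
locally free. By Grothendieck duality, so are all the sheaves $R^if_*\cO_{\cW}$. Since $f$ is flat,
their formation commutes with base change. Hence $h^i(W,\cO_W)=h^i(V,\cO_V)$ for all $i$.
\end{proof}

\begin{para}\label{para:transfer}\textbf{Transfer.}
By the Ax--Kochen--Ershov theorem (see \cite{vdD}), two henselian valued fields of residue
characteristic zero are elementarily equivalent if their residue fields and their ordered value
groups are. Each of the following properties of a field of characteristic zero is invariant under
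elementary equivalence:
\begin{itemize}
\item[$\circ$] property \Er;
\item[$\circ$] every smooth projective $\cO$-acyclic variety has a rational point;
\item[$\circ$] every smooth projective rationally connected variety has a rational point.
\end{itemize}
Indeed, fix the number of variables and the degrees of a system of homogeneous equations. The
coefficients for which the zero scheme is smooth with prescribed numbers $h^i(\cO)$, or smooth and
rationally connected, form a constructible set over $\Q$ (see \cite[IV.3.11]{Kol96} for the
latter). So each property is expressed by a set of first-order sentences.
\end{para}

\begin{proof}[Proof of Theorem~\ref{thm:key}]
Let $\kappa$ be the residue field. By \ref{para:transfer}, we may assume that
$K=\kappa\{y^\Lambda\}$ with $\Z[1/r]\subseteq\Lambda\subseteq\Q$ and $\Lambda=r\Lambda$. A smooth
projective $\cO$-acyclic $K$-variety descends to some $\kappa\{y^{1/n}\}$. Renaming $y^{1/n}$ as
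$y$ and rescaling $\Lambda$, we may assume that it comes from a variety $V$ over $\kappa\{y\}$.

We form $W$ as in \ref{para:models}, and write $M=r^ae$ with $e$ prime to $r$. By
Lemma~\ref{lem:acyclic} and Proposition~\ref{prop:fixed}, some $w\in W(\kappa)$ is fixed by
$\mu_e$. By Lemma~\ref{lem:lift}\eqref{lift:b}, at its image $x$ the integer $g$ is a power of $r$
and $u(x)$ is a $g$-th power. The group $\Lambda$ is dense and contains $1/g$, so
Lemma~\ref{lem:lift}\eqref{lift:a} gives a $K$-point.
\end{proof}

\section{Conjecture~\ref{conj} for henselian fields with PAC residue field.}\label{sec:main}

We now prove Theorem~\ref{thm:main} and Corollary~\ref{cor:arith}. We first derive condition
\eqref{it:crit} from the $C_1$ property. We then turn it into the structural description of
Proposition~\ref{prop:structure}.

Let $K$ be a henselian valued field with value group $\Gamma$ and residue field $k$ of
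characteristic zero. A convex subgroup $\Delta\subseteq\Gamma$ defines a coarser henselian
valuation on $K$, with value group $\Gamma/\Delta$. We denote its residue field by $K_\Delta$. It
is henselian, with value group $\Delta$ and residue field $k$. We shall use the following facts.
\begin{enumerate}[(F1)]
\item If $\Delta\subseteq\Delta'$, then $K_\Delta$ is a residue field of $K_{\Delta'}$. So every
degree of a finite extension of $K_\Delta$ is also the degree of an extension of $K_{\Delta'}$.
\item The field $K_\Delta$ is $r$-special if and only if $k$ is $r$-special and $\Delta$ is
divisible by every prime other than $r$. Indeed, the degree of a finite extension of $K_\Delta$ is
the product of its residue degree and its ramification index, which gives the `if' part.
Conversely, extensions of $k$ lift, and over an $r$-special field every polynomial of degree prime
to $r$ has a root.
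\item As $\Gamma/\Delta$ is torsion-free, for every prime $\ell$ there is an exact sequence
\[
0\to\Delta/\ell\Delta\to\Gamma/\ell\Gamma\to(\Gamma/\Delta)/\ell(\Gamma/\Delta)\to0 .
\]
\end{enumerate}

The anisotropic form in the next proof is the one underlying the examples of Ax \cite{Ax}.

\begin{prop}\label{prop:necessary}
Suppose that $K$ is $C_1$, and let $\ell$ be a prime with $\Gamma\neq\ell\Gamma$. Then
$(\Gamma:\ell\Gamma)=\ell$, and $K_{\Delta_\ell}$ is $r$-special for some prime $r\neq\ell$.
\end{prop}

\begin{proof}
A diagonal form of degree $\ell$ whose coefficients have distinct valuations modulo $\ell\Gamma$
is anisotropic. Hence $(\Gamma:\ell\Gamma)=\ell$.

Put $F=K_{\Delta_\ell}$ and $G=\Gamma/\Delta_\ell$, and let $v\colon K^\times\to G$ be the coarser
valuation. By (F3), there is a $t\in K^\times$ with $v(t)\notin\ell G$. We claim that every monic
polynomial over $F$ of degree $d=\ell^m$ has a root. Otherwise, we lift such a polynomial to a
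monic one and homogenise it. The resulting binary form $N$ over $K$ satisfies
$v(N(a,b))=d\min(v(a),v(b))$ for $(a,b)\neq(0,0)$. Since $G$ is torsion-free, $v(t)$ has order $d$
in $G/dG$. The nonzero terms of
\[
\sum_{j=0}^{d-1}t^jN(a_j,b_j)
\]
therefore have distinct valuations. This is an anisotropic form of degree $d$ in $2d$ variables,
a contradiction.

We may assume that $F$ is not algebraically closed. Let $n$ be the greatest common divisor of the
degrees of its nontrivial finite extensions. Every large multiple of $n$ is a sum of such degrees,
hence is the degree of a polynomial without a root. By the claim, $n$ does not divide any power of
$\ell$. So $n$ has a prime factor $r\neq\ell$. In a finite Galois extension of $F$, the fixed field
of a Sylow $r$-subgroup has degree prime to $r$, and so equals $F$. Thus $F$ is $r$-special.
\end{proof}

Next, we supply the fields with property \Er{} that will be needed. Case \eqref{E:b} below is a
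case of the theorem of Esnault--Levine--Wittenberg \cite{ELW}, whose short argument we recall.

\begin{prop}\label{prop:Er}
Let $F$ be an $r$-special henselian valued field with residue field $\kappa$ of characteristic
zero. Then $F$ satisfies \Er{} in each of the following cases:
\begin{enumerate}[\upshape(a)]
\item\label{E:a} $\kappa$ is PAC and the value group is divisible;
\item\label{E:b} $\kappa$ is algebraically closed and the value group is elementarily equivalent
to $\Z_{(r)}$.
\end{enumerate}
\end{prop}

\begin{proof}
It suffices to test \Er{} on connected schemes.

\eqref{E:a}: The field $\kappa$ is $r$-special. Let $Z$ be a connected smooth projective
$\kappa$-scheme without a rational point. Since $\kappa$ is PAC, the field $H^0(Z,\cO_Z)$ is a
nontrivial extension of $\kappa$. Its degree is a multiple of $r$ and divides $\chi(\cO_Z)$. Hence
$\kappa$ satisfies \Er. This settles the case of the trivial value group.

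Otherwise, by \ref{para:transfer}, we may take $F=\kappa\{y^{\Q}\}$. After renaming $y$, a connected
smooth projective $F$-scheme without a rational point comes from a scheme $V$ over $\kappa\{y\}$.
We form $W$ as in \ref{para:models}. Lemma~\ref{lem:lift}, with $e=1$ and $\Lambda=\Q$, shows that
$W(\kappa)=\emptyset$. By Lemma~\ref{lem:devissage}, $r$ divides $\chi(\cO_W)=\chi(\cO_V)$.

\eqref{E:b}: In the same way, we take $F=\kappa\{y^{\Z_{(r)}}\}$ and a connected smooth projective
$V$ over $\kappa\{y\}$ with $V(F)=\emptyset$. Apply Lemma~\ref{lem:lift}\eqref{lift:a} at a general
closed point of each component of $\cV_0$. It shows that all the multiplicities are divisible by
$r$. Write $\cV_0=rD$. The line bundle $\cO_D(rD)$ is trivial, so the polynomial
$j\mapsto\chi(\cO_D(jD))$ is periodic, hence constant. Consequently,
\[
\chi(\cO_V)=\chi(\cO_{rD})=\sum_{j=0}^{r-1}\chi(\cO_D(-jD))=r\,\chi(\cO_D).\qedhere
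\]
\end{proof}

An ordered abelian group is \emph{regular} if its quotient by every nonzero convex subgroup is
divisible. We recall the classification of Robinson and Zakon \cite{RZ} (see \cite{Con} for this
form of the definition). A discrete regular group is elementarily equivalent to $\Z$. Two nonzero
dense regular groups with the same finite indices $(G:\ell G)$, for all primes $\ell$, are
elementarily equivalent.

\begin{lem}\label{lem:regular}
Suppose that $(\Gamma:\ell\Gamma)\leqslant\ell$ for all primes $\ell$. Let
$\Delta\subsetneq\Delta'$ be convex subgroups of $\Gamma$, and let $P$ be the set of primes $\ell$
for which $\Delta'/\Delta$ is not $\ell$-divisible. If $\Delta_\ell=\Delta$ for all $\ell\in P$,
then $\Delta'/\Delta$ is elementarily equivalent to a nonzero subgroup of $\Q$. If moreover
$P=\{r\}$, this subgroup can be taken to be $\Z_{(r)}$.
\end{lem}

\begin{proof}
Let $\Delta\subsetneq\Delta''\subseteq\Delta'$ be convex. For $\ell\in P$, the group $\Delta''$ is
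not $\ell$-divisible, so $\Delta'/\Delta''$ is $\ell$-divisible by (F3). It is also
$\ell$-divisible for $\ell\notin P$. Hence $\Delta'/\Delta$ is regular. By (F3), its index at
$\ell$ equals $\ell$ for $\ell\in P$.

If $\Delta'/\Delta$ is discrete, it is elementarily equivalent to $\Z$, and $P$ contains all primes.
Otherwise, it suffices to name a dense subgroup of $\Q$ with the same indices. If $P$ omits a
prime, we take $\Z[1/\ell:\ell\notin P]$. If $P$ contains all primes, we take the group of rational
numbers with squarefree denominator.
\end{proof}

\begin{prop}\label{prop:structure}
Suppose that $k$ is PAC, that $\Gamma$ is not divisible, and that condition \eqref{it:crit} of
Theorem~\ref{thm:main} holds. Then there is a convex subgroup $\Delta$ such that $\Gamma/\Delta$ is
elementarily equivalent to a nonzero subgroup of $\Q$, and such that
\begin{enumerate}[\upshape(a)]
\item\label{S:a} either $K_\Delta$ is algebraically closed,
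\item\label{S:b} or, for some prime $r$, the group $\Gamma/\Delta$ is $r$-divisible and $K_\Delta$
satisfies \Er.
\end{enumerate}
\end{prop}

\begin{proof}
Let $P$ be the nonempty set of primes $\ell$ with $\Gamma\neq\ell\Gamma$. By (F2), the hypothesis
says that, for $\ell\in P$, we have $(\Gamma:\ell\Gamma)=\ell$ and $K_{\Delta_\ell}$ is
$r_\ell$-special for a prime $r_\ell\neq\ell$.

Suppose first that $K_{\Delta_\ell}$ is algebraically closed for all $\ell\in P$. Then these groups
$\Delta_\ell$ are divisible. By their maximality, they all equal a single group
$\Delta\neq\Gamma$. Lemma~\ref{lem:regular} applies to $\Delta\subsetneq\Gamma$, and we are in
case \eqref{S:a}.

Otherwise, choose $\ell\in P$ such that $K_{\Delta_\ell}$ is not algebraically closed. Put
$\Delta=\Delta_\ell$ and $r=r_\ell$. Let $\ell'$ be any prime for which $\Gamma/\Delta$ is not
$\ell'$-divisible. By (F3), we have $\ell'\in P$ and $\Delta$ is $\ell'$-divisible. Hence
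$\Delta\subseteq\Delta_{\ell'}$. By (F1), the field $K_{\Delta_{\ell'}}$ has a nontrivial extension
of $r$-power degree, so $r_{\ell'}=r$. This has two consequences. First, $\ell'\neq r$, which shows
that $\Gamma/\Delta$ is $r$-divisible. Second, $\Delta_{\ell'}$ is $\ell$-divisible by (F2), so
that $\Delta_{\ell'}=\Delta$. Thus Lemma~\ref{lem:regular} again applies to
$\Delta\subsetneq\Gamma$.

It remains to check \Er{} for the $r$-special field $K_\Delta$. If $\Delta$ is divisible, this is
Proposition~\ref{prop:Er}\eqref{E:a}. If not, then $r$ is the only prime by which $\Delta$ is not
divisible. Therefore $r\in P$ and $\Delta_r\subsetneq\Delta$. The field $K_{\Delta_r}$ is
$r$-special by (F1). By hypothesis, it is also special for a prime other than $r$. So it is
algebraically closed. By Lemma~\ref{lem:regular}, the group $\Delta/\Delta_r$ is elementarily
equivalent to $\Z_{(r)}$. We conclude by applying Proposition~\ref{prop:Er}\eqref{E:b} to the
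valuation on $K_\Delta$ with value group $\Delta/\Delta_r$ and residue field $K_{\Delta_r}$.
\end{proof}

We need two more known results. The first is due to Graber, Harris and Starr, and the second to
Hogadi and Xu.

\begin{prop}[\cite{GHS}]\label{prop:GHS}
A smooth projective rationally connected variety over the function field of a curve over an
algebraically closed field of characteristic zero has a rational point.
\end{prop}

\begin{prop}[{\cite[Theorem~1.2 and Corollary~1.5]{HX}}]\label{prop:HX}
Let $F$ be a field of characteristic zero.
\begin{enumerate}[\upshape(a)]
\item\label{HX:a} Let $Y\to C$ be a projective surjection from an integral $F$-variety to a smooth
curve, with smooth and rationally connected generic fibre. Then the fibre over any point of $C(F)$
contains a geometrically integral $F$-subvariety.
\item\label{HX:b} If every smooth projective rationally connected $F$-variety has an $F$-point,
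then $F$ is $C_1$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The implication \eqref{it:RC}$\Rightarrow$\eqref{it:C1} is Proposition~\ref{prop:HX}\eqref{HX:b}.
The implication \eqref{it:C1}$\Rightarrow$\eqref{it:crit} follows from
Proposition~\ref{prop:necessary} and (F2). We assume \eqref{it:crit} and prove \eqref{it:RC}.

Suppose that $\Gamma$ is divisible. If $\Gamma=0$, then $K$ is PAC and there is nothing to prove.
Otherwise, by \ref{para:transfer}, we may assume that $K=k\{y^{\Q}\}$ and that the given variety
comes from a variety $V$ over $k\{y\}$. We form $\cW\to C'$ as in \ref{para:models}. By
Proposition~\ref{prop:HX}\eqref{HX:a}, the fibre $W$ contains a geometrically integral subvariety.
So it has a $k$-point. Lemma~\ref{lem:lift}, with $e=1$ and $\Lambda=\Q$, gives
$V(K)\neq\emptyset$.

Suppose that $\Gamma$ is not divisible. We equip $K$ with the coarser valuation given by
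Proposition~\ref{prop:structure}. In case \eqref{S:a}, the field $K$ is elementarily equivalent to
some $K_\Delta\{y^\Lambda\}$. The latter is algebraic over $K_\Delta(y)$, so
Proposition~\ref{prop:GHS} and \ref{para:transfer} give \eqref{it:RC}. In case \eqref{S:b}, the
hypotheses of Theorem~\ref{thm:key} hold. Smooth projective rationally connected varieties in
characteristic zero are $\cO$-acyclic, by \cite[IV.3.8]{Kol96} and Hodge symmetry. Hence they have
$K$-points.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:arith}]
Suppose that no $p_0$ works. Then there are henselian valued $C_1$ fields $K_j$, with residue
fields $k_j$ algebraic over $\F_{p_j}$ and $p_j\to\infty$, and points $s_j\in S(K_j)$ that do not
lift to $X(K_j)$. Let $K$ be a nonprincipal ultraproduct of the valued fields $K_j$. It is henselian
and $C_1$, and its residue field $k$ is the ultraproduct of the $k_j$. In particular, $k$ has
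characteristic zero.

Any variety over $k_j$ is defined over a finite subfield with at least $p_j$ elements. By the
Lang--Weil estimates \cite{LW}, geometrically integral $k_j$-varieties defined by equations of
bounded size have rational points for all large $j$. Hence $k$ is PAC.

The points $s_j$ define a point $s\in S(K)$. By Theorem~\ref{thm:main}, the fibre $X_s$ has a
$K$-point. By {\L}o\'s's theorem, some $s_j$ lifts to $X(K_j)$, a contradiction.
\end{proof}

\end{document}
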